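\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\T}{\mathsf T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
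\newcommand{\eps}{\varepsilon}

\title{\bfseries Brown Measure Convergence for Polynomials\\
in Interacting and Sparse Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the eigenvalue distribution of every noncommutative
polynomial converges to the Brown measure in two settings beyond
independent Wigner matrices. The first requires no independence and no
freeness: the conclusion holds for every norm-bounded sequence of
Hermitian tuples with convergent joint moments and bounded normalized
Fisher information. This covers interacting multi-matrix models. The
second requires no mean-field structure: the conclusion holds for real
or complex matrices whose entries have bounded densities and any
symmetric stochastic variance profile with polylogarithmically small
entries and nondegenerate diagonal. It also holds for band matrices in
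any dimension whose bandwidth diverges arbitrarily slowly. For Gaussian
entries and polylogarithmically small variances, the spectrum converges
in Hausdorff distance. No least singular value is estimated. We show
instead that modifying a few rows of the inputs cannot increase a
determinant at exponential scale, and we construct a modification whose
determinant attains the Fuglede--Kadison value.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{The problem and the results}
Let $X=X^{(N)}=(X_1,\ldots,X_k)$ be a tuple of random Hermitian
$N\times N$ matrices. Suppose that its joint moments converge to those
of a tuple $x$ of selfadjoint operators in a tracial von Neumann algebra
$(\mathcal M,\tau)$. For a noncommutative polynomial $P$ with complex
coefficients, put
\[
 U_{P(X)}(z)=\frac1N\log|\det(P(X)-z)|,\qquad
 U_{P(x)}(z)=\tau\log|P(x)-z|.
\]
The Laplacians of these functions, divided by $2\pi$, are the empirical
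eigenvalue distribution $\mu_{P(X)}$ and the Brown measure $\mu_{P(x)}$
\cite{Brown}. We ask when the first converges to the second. Moment
convergence is not enough, since nilpotent Jordan blocks converge in
$*$-moments to a Haar unitary.

Belinschi, \'Sniady and Speicher \cite{BSS} predicted convergence for
independent Wigner matrices. Collins, Kitagawa, Miyagawa, Yuan and Zhong
\cite{CKMYZ} proved it for GUE matrices, and Han \cite{HanWigner} for
Wigner matrices with bounded densities. Both proofs rest on polynomial
bounds for a least singular value. These bounds use two features of the
Wigner model: the entries are independent, and their variances are all
of order $1/N$. Our first theorem dispenses with the first feature, and
our second theorem with the second.

Write $\|X\|=\max_j\|X_j\|$. If $X$ has a density $f_N$ with
$\sqrt{f_N}\in H^1$, its \emph{normalized Fisher information} is
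\[
 \Phi(X)=N^{-3}\,\E\|\nabla\log f_N(X)\|_{\HS}^2,
\]
where the gradient refers to the inner product $\sum_j\Tr(X_jY_j)$.
Otherwise $\Phi(X)=\infty$. For $k$ independent normalized GUE matrices,
$\Phi=k$.

\begin{theorem}[Bounded Fisher information]\label{thm:fisher}
Suppose that
\begin{enumerate}[label=(\roman*)]
\item $\sup_N\Phi(X^{(N)})<\infty$;
\item the random variables $\|X^{(N)}\|$ are tight;
\item $N^{-1}\Tr Q(X^{(N)})\to\tau(Q(x))$ in probability for every
polynomial $Q$.
\end{enumerate}
Then, for every polynomial $P$, $\mu_{P(X)}\to\mu_{P(x)}$ weakly in
probability. Moreover, $U_{P(X)}(z)\to U_{P(x)}(z)$ in probability for
every $z\ne P(0)$.
\end{theorem}

No independence or invariance is assumed, and the limit need not be a
free family. For example, (i) holds for $D+tG$, where $G$ is a GUE tuple,
$t>0$ is fixed, and $D$ is any tuple independent of $G$. The main
application is to Gibbs measures.

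\begin{corollary}[Multi-matrix models]\label{cor:gibbs}
Let $X^{(N)}$ have density proportional to $\exp(-N\Tr\mathsf V(X))$ for
a selfadjoint polynomial $\mathsf V$, and suppose that
$\sup_N\E\|X^{(N)}\|^{2\deg\mathsf V}<\infty$. Along every subsequence on
which the joint moments converge in probability to those of a tuple $x$,
we have $\mu_{P(X)}\to\mu_{P(x)}$ weakly in probability for every $P$.
\end{corollary}

Indeed, $\nabla\log f_N$ is $-N$ times the cyclic gradient of
$\mathsf V$, so the moment bound gives (i) and (ii). The corollary needs
neither convexity nor weak coupling. Its hypotheses are known to hold
along the whole sequence for small convex perturbations of the Gaussian
potential \cite{GMS}.

We turn to sparse matrices. Let $S=S^{(N)}$ be a symmetric $N\times N$
matrix with nonnegative entries and row sums one, and put
\begin{equation}\label{eq:model}
 X_j(a,b)=\overline{X_j(b,a)}=\sqrt{S_{ab}}\,\xi_{ab,j}\qquad(a\le b).
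\end{equation}
The vectors $\xi_{ab}=(\xi_{ab,j})_{j\le k}$ are independent and
centered. The diagonal ones lie in $\R^k$. The others all lie in $\R^k$
(the \emph{real case}) or all in $\C^k$ (the \emph{complex case}), and
satisfy $\E\xi_{ab}\xi_{ab}^*=I_k$. For a fixed $K\ge1$, each $\xi_{ab}$
has a density bounded by $K$ on its space, and
$\E|\xi_{ab}|^{2+1/K}\le K$. Let $s=(s_1,\ldots,s_k)$ be a free standard
semicircular family.

\begin{theorem}[Sparse and band matrices]\label{thm:sparse}
There is $C_0=C_0(K)>3$ with the following property. Suppose that one of
these conditions holds:
\begin{enumerate}[label=(\alph*)]
\item $\max_{a,b}S_{ab}\le(\log N)^{-C_0}$ and $\min_aS_{aa}\ge N^{-K}$;
\item the indices are the points of a torus $(\Z/N_1\Z)^d$ of fixed
dimension, and for some integers $W\le N_1$ tending to infinity,
\[
 S_{ab}=0\ \text{ if }|a-b|_\infty>W,\qquad
 \max_{a,b}S_{ab}\le W^{-1/K},\qquad \min_aS_{aa}\ge W^{-K}.
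\]
\end{enumerate}
Then, for every polynomial $P$, almost surely
$\mu_{P(X)}\to\mu_{P(s)}$ weakly. For every $z\ne P(0)$ and $t>0$ there is
$c>0$ such that, for large $N$,
\begin{equation}\label{eq:deviation}
 \Pp\{|U_{P(X)}(z)-U_{P(s)}(z)|>t\}\le\exp\bigl(-cN/(\log N)^2\bigr).
\end{equation}
\end{theorem}

Part (a) assumes nothing about connectivity or expansion. It applies to
every regular graph of degree at least $(\log N)^{C_0}$ with a loop at
each vertex. In part (b) the bandwidth may diverge as slowly as one
wishes; for bounded bandwidth even the semicircle law fails. By passing to
real and imaginary parts, the complex case includes all $*$-polynomials
in non-Hermitian matrices with independent complex entries and profile $S$.

\begin{corollary}[Convergence of the spectrum]\label{cor:hausdorff}
In case (a), suppose that the variables $\xi_{ab,j}$ are independent
standard real or complex Gaussians. Then almost surely
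$\spec P(X)\to\spec P(s)$ in Hausdorff distance. In particular, the
spectral radius converges.
\end{corollary}

\begin{remark}[Scope]
Our method needs densities and does not treat discrete entries. In
Theorem~\ref{thm:sparse} the matrices share one profile. We do not know
whether the logarithmic condition in (a) can be weakened to
$\max S_{ab}\to0$ for general polynomials.
\end{remark}

\subsection{Main ideas}
\paragraph{Modifying a few rows.}
Linearization reduces the problem to the determinant of a pencil
$T(X)=I+\sum_jB_j\otimes X_j$. Regularization bounds this determinant
from above, and the difficulty is the lower bound. The determinant has
bounded degree in the entries of any one row of $X$. We deduce that
$\log|\det T(X)|$ is within $o(N)$ of its maximum over \emph{all}
modifications of $N/(\log N)^3$ rows and columns
(Theorem~\ref{thm:modify}). The modification may depend on $X$ and need
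not be Hermitian. It therefore suffices to construct a single good
modification.

\paragraph{Holes and wires.}
If $T(X)$ has few small singular values, then deleting a few rows and
columns, which we call \emph{holes}, leaves a minor of the right size.
A modification of $X$ cannot delete a single row of the pencil, because
each entry of $X$ occurs in a whole block. However, a path of modified
vertices, a \emph{wire}, contributes an arbitrary long word in the $B_j$.
By Burnside's theorem these words span all matrices. Wires joining the
row holes to the column holes thus extract the minor
(Proposition~\ref{prop:wires}).

\paragraph{Counting small singular values.}
For Theorem~\ref{thm:fisher}, wires can be placed anywhere, and it remains
to show that there are few holes. We integrate by parts against the
unknown density, uniformly over polynomials, and then reduce the degree
one step at a time (Proposition~\ref{prop:count}).

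\paragraph{Routing on a sparse graph.}
For Theorem~\ref{thm:sparse}, wires must follow edges of the graph, so row
holes and column holes must balance across every cut. The Dyson equation
shows that the difference of their densities is the divergence of a small
current (Proposition~\ref{prop:local}). After removing the narrow cuts,
we reserve a sparse network that can carry this current. The max-flow
min-cut theorem then produces the wires.

\subsection{Related literature}
\paragraph{Convergence to Brown measures.}
Before \cite{CKMYZ,HanWigner}, polynomials in Ginibre matrices without
adjoints were treated in degree two by Cook, Guionnet and Husson
\cite{CGH} and in all degrees by Han \cite{HanGinibre}. We take from
\cite{HanGinibre} the reduction to irreducible pencils. The doubled
coefficient algebra that we use in the real case also appears in
\cite{HanWigner}. That paper covers, in the mean-field setting, mixed
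real and complex families and real matrices with their transposes, which
are outside \eqref{eq:model}. From \cite{CKMYZ} we use an inequality for
the Dyson equation and, for Corollary~\ref{cor:hausdorff}, the equality
of spectrum and Brown support. The effect of adding Gaussian noise to a
single matrix was studied in \cite{Sniady,GWZ}. We know of no earlier
convergence theorem for general polynomials in interacting matrices.

\paragraph{Band matrices and variance profiles.}
For one matrix with independent entries, the circular law was obtained
for sublinear bandwidths in \cite{JJLO,Tikhomirov} and for arbitrary
diverging bandwidths in \cite{HanBand}. The closest result to
Theorem~\ref{thm:sparse} is due to Han and Song \cite{HanSong}. Under
regularity assumptions on the entries, they prove the circular law for
every doubly stochastic profile whose largest variance tends to zero, and
an elliptic analogue for symmetric profiles. Their second-moment method
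also departs from the usual singular-value approach. For these
polynomials of degree one, their condition on the profile is weaker than
ours. Our contribution is the case of arbitrary polynomials.

\paragraph{Other ingredients.}
The degree reduction in Section~\ref{sec:fisher} is a finite-dimensional
version of arguments for free Fisher information in \cite{MSW,CS,BM}.
Martingale concentration of logarithmic determinants is a familiar
device. Keeping a few vertices in reserve to recover the last singular
values is in the spirit of \cite{SSS}. The stability argument in
Proposition~\ref{prop:local} follows \cite{HT}, and
Lemma~\ref{lem:pieces} is a variant of the standard expander
decomposition.

\subsection{Organization}
Section~\ref{sec:prelim} reduces both theorems to irreducible pencils.
Section~\ref{sec:modify} develops the tools common to the two proofs.
Theorem~\ref{thm:fisher} is proved in Section~\ref{sec:fisher}, and
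Theorem~\ref{thm:sparse} and Corollary~\ref{cor:hausdorff} in
Section~\ref{sec:sparse}.

\section{Technical preliminaries}\label{sec:prelim}
We write $\Tr$ and $\|\cdot\|_{\HS}$ for the unnormalized trace and
Hilbert--Schmidt norm, and $\tr$ and $\|\cdot\|_2$ for the normalized
ones. The matrix obtained from $T$ by \emph{deleting} the rows $I$ and the
columns $J$ is $T[I,J]$. Constants $C,c>0$ may depend on all fixed data,
but not on $N$.

\subsection{Potentials and irreducible pencils}

\begin{lemma}\label{lem:potentials}
Let $\mu_N$ be random compactly supported probability measures, and let
$\mu$ be a deterministic one, with logarithmic potentials $U_N,U$. If, for
almost every $z$, $U_N(z)\to U(z)$ almost surely or in probability, then
$\mu_N\to\mu$ weakly in the same sense.
\end{lemma}
\begin{proof}
By Fubini's theorem and passage to subsequences, we may assume that the
$\mu_N$ are deterministic. Put $c_N=\int\log^+|\lambda|\dd\mu_N$. On any
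disk, the functions $z\mapsto\log|z-\lambda|-\log^+|\lambda|$ are bounded
in $L^2$ uniformly in $\lambda$, and hence so are $U_N-c_N$. Convergence
almost everywhere forces $c_N$ to be bounded. Thus $U_N\to U$ locally in
$L^1$. Taking Laplacians gives vague convergence to a probability
measure, hence weak convergence.
\end{proof}

For $B=(B_1,\ldots,B_k)\in M_m(\C)^k$, put
\[
 T(x)=I+\sum_jB_j\otimes x_j,\qquad
 v_t(x)=\tfrac12(\Tr\otimes\tau)\log\bigl(T(x)T(x)^*+t^2\bigr),\qquad
 v(x)=\lim_{t\downarrow0}v_t(x).
\]
For matrices, $v(X)=N^{-1}\log|\det T(X)|$. We call $B$ \emph{irreducible}
if it is nonzero and the $B_j$ have no nontrivial common invariant
subspace. By Burnside's theorem, the words $B_w=B_{j_1}\cdots B_{j_r}$ of
length at most $m^2$ then span $M_m(\C)$.

\begin{lemma}[Linearization]\label{lem:linear}
For every $P$ and $z\ne P(0)$ there are finitely many irreducible tuples,
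with pencils $T^{(i)}$ and potentials $v^{(i)}$, such that
\[
 U_{P(x)}(z)=\log|P(0)-z|+\sum_iv^{(i)}(x)
\]
for all tuples of matrices or operators $x$. If $P(x)-z$ is invertible,
then $T^{(i)}(x)^{-1}=A_1(P(x)-z)^{-1}A_2+A_3$, where $A_1,A_2,A_3$ are
fixed matrices of polynomials evaluated at $x$.
\end{lemma}
\begin{proof}
By \cite[Lemma 2.13 and Corollary 2.14]{CKMYZ}, both assertions hold with
a single pencil, which may be reducible. A change of basis makes its
coefficients block upper triangular, with each diagonal block irreducible
or zero. The determinant is the product of those of the diagonal blocks
\cite[Proposition 2.8]{CKMYZ}, and their inverses are blocks of the
inverse.
\end{proof}

It therefore suffices to prove that $v(X)\to v(x)$ for these irreducible
tuples.

\subsection{The Dyson equation}
The Hermitization of $T(x)$ is
\[
 \cH=\begin{pmatrix}0&T\\T^*&0\end{pmatrix}
 =\mathcal J\otimes1+\sum_j\mathcal A_j\otimes x_j,\qquad
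 \mathcal J=\begin{pmatrix}0&I\\I&0\end{pmatrix},\quad
 \mathcal A_j=\begin{pmatrix}0&B_j\\B_j^*&0\end{pmatrix}.
\]
The diagonal blocks of $(it-\cH)^{-1}$ are $-it(TT^*+t^2)^{-1}$ and
$-it(T^*T+t^2)^{-1}$. Put $\cS(M)=\sum_j\mathcal A_jM\mathcal A_j$.

Let $\cS'$ be a completely positive map on a finite-dimensional
$C^*$-algebra, and let $\Im\Lambda>0$. By \cite{HRS}, the equation
$M^{-1}=\Lambda-\cS'(M)$ has exactly one solution $M(\Lambda)$ with
$\Im M<0$. It is the conditional expectation of the resolvent of an
operator-valued semicircular element. The resolvent identity gives
\begin{equation}\label{eq:stability}
 \|M(\Lambda)-M(\Lambda')\|\le t^{-2}\|\Lambda-\Lambda'\|
 \qquad(\Im\Lambda,\Im\Lambda'\ge t).
\end{equation}
For $x=\sqrt\sigma\,s$, the matrix
$M^\sigma(t)=(\mathrm{id}\otimes\tau)(it-\cH)^{-1}$ solves
$M^{-1}=it-\mathcal J-\sigma\cS(M)$.

\begin{lemma}\label{lem:free}
If $B$ is irreducible, the two diagonal blocks of $M^\sigma(t)$ are
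bounded uniformly in $t>0$ and $\sigma\in[1/2,1]$. Consequently $v(s)$ is
finite, and $v_t(\sqrt\sigma\,s)\to v(s)$ as $t\downarrow0$ and
$\sigma\uparrow1$.
\end{lemma}
\begin{proof}
Write the blocks as $-iY$ and $-iY'$, so that $Y,Y'>0$ and
$\Tr Y=\Tr Y'$. We may assume $t\le1$. Put
$\Psi(D)=\sigma\sum_jB_jDB_j^*$. By
\cite[Proposition 5.7 and Lemma 5.9]{CKMYZ},
\[
 Y\le(t+\Psi(Y'))^{-1},\qquad t+\Psi(Y')\le CY'.
\]
Iterating the second inequality and using Burnside's theorem gives
\[
 CY'\ge\sum_{|w|\le m^2}B_wY'B_w^*\ge c(\Tr Y')I.
\]
Since $\Psi(I)\ge cI$, the first inequality yields $\Tr Y\le C/\Tr Y'$.
This proves the bound. It follows that
$0\le\partial_tv_t(\sqrt\sigma\,s)=\Tr Y\le C$. As $v_t(\sqrt\sigma\,s)$ is
continuous in $\sigma$ for fixed $t>0$, the last assertion follows.
\end{proof}

\section{Modifying a few rows}\label{sec:modify}
We first prove that a few rows can be modified at no cost. We then show
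how to find a large minor and how to extract it by such a modification.

\subsection{The modification principle}
Fix $K$. Consider a graph on $[N]$, with loops allowed, in which every
vertex meets at most $n$ edges. Assume $3\le n\le N$ and put $L=\log n$.
Each edge carries a real random vector $\xi_e$ of dimension at most $K$.
These vectors are independent, have densities bounded by $n^K$, and satisfy
$\E|\xi_e|\le n^K$. For a polynomial $f$, let $\|f\|$ be the largest
modulus of a coefficient.

\begin{lemma}\label{lem:oneblock}
Let $f\ne0$ be a complex polynomial of degree at most $K$ in at most $n$
of the vectors $\xi_e$. Then
\[
 \E\exp\Bigl(\frac1{CL}\Bigl|\log\frac{|f(\xi)|}{\|f\|}\Bigr|\Bigr)\le2.
\]
Consequently $\E\log|f(\xi)|\ge\log|f(\zeta)|-CL$ at every complex point
$\zeta$ whose coordinates have modulus at most $n^K$.
\end{lemma}
\begin{proof}
Normalize $\|f\|=1$, and let $Y$ be one plus the sum of the moduli of the
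variables. Then $|f|\le Y^K$ and $\E Y\le n^C$. This controls the upper
tail of $|f(\xi)|$, and likewise $|f(\zeta)|\le n^C$. It remains to prove
that $\Pp\{|f|\le t\}\le n^Ct^c$ for $t<1/4$. We use induction on the
degree, the constant case being trivial.

If all nonconstant coefficients have modulus at most $t^{1/2}$, then
$|f|\ge1-t^{1/2}Y^K$ and Markov's inequality applies. Otherwise, choose a
vector $\xi_e$ occurring in a monomial with a larger coefficient. As a
polynomial in $\xi_e$, $f$ has a coefficient $g$ of lower degree in the
other vectors, with $\|g\|\ge t^{1/2}$. By induction, $|g|\ge t^{3/4}$
outside an event of probability $n^Ct^c$. Condition on such values of the
other vectors. By the Remez inequality \cite{BG}, the set $\{|f|\le t\}$
occupies a fraction at most $Ct^{1/(4K)}$ of any centered cube of side
$R\ge1$. Its probability is therefore at most
$Cn^K(R^Kt^{1/(4K)}+1/R)$. Take $R$ to be a small negative power of $t$.
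\end{proof}

Let $F\ne0$ be a polynomial in all the $\xi_e$ that has degree at most $K$
in the variables on the edges meeting any one vertex. For $A\subset[N]$,
let $F_A(\xi)$ be the maximum of $|F(\zeta)|$ over the complex points
$\zeta$ that agree with $\xi$ on the edges not meeting $A$ and whose other
coordinates have modulus at most $n^K$.

\begin{theorem}[Modification principle]\label{thm:modify}
Fix $0<t<1$. If $n$ is large, then outside an event of probability
$\exp(-ct^2N/L^2)$,
\[
 \bigl|\log|F(\xi)|-\E\log|F|\bigr|\le tN,\qquad
 \max_{|A|\le N/L^3}\log F_A(\xi)\le\E\log|F|+tN.
\]
\end{theorem}
\begin{proof}
\textit{Step 1: concentration.}
The variable $Y=\log|F(\xi)|$ is integrable, by Lemma~\ref{lem:oneblock}
with constants depending on $N$. Assign each edge to one of its endpoints,
and expose the resulting $N$ groups of variables in order. Almost surely,
$F$ is a nonzero polynomial in group $a$ when the other groups are fixed.
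Let $Y_a$ be the logarithm of its coefficient norm. Since $Y_a$ does not
depend on group $a$, the $a$th martingale increment of $Y$ equals that of
$Y-Y_a$. By Lemma~\ref{lem:oneblock} and Jensen's inequality, this
increment is conditionally subexponential at scale $CL$. Hence
\begin{equation}\label{eq:mgf}
 \E e^{\lambda(Y-\E Y)}\le e^{C\lambda^2L^2N}\qquad(|\lambda|\le c/L).
\end{equation}
Taking $\lambda=\pm ct/L^2$ proves the first estimate.

\textit{Step 2: modifications.}
Let $Y^A$ be the conditional expectation of $Y$ given the edges not
meeting $A$. Divide the other edges into $|A|$ groups as above. Start from
a point $\zeta$ attaining $F_A(\xi)$, and replace its groups by random ones,
one at a time. Lemma~\ref{lem:oneblock} gives $Y^A\ge\log F_A-CL|A|$. By
Jensen's inequality, $Y^A$ also satisfies \eqref{eq:mgf}. There are at most
$\exp(CNL^{-3}\log L)$ sets $A$, so a union bound completes the proof.
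\end{proof}

We apply this to $F=\det T(X)$. It equals one at $X=0$ and has degree at
most $2m$ in the entries of any one row and column of $X$.

\subsection{Large minors}

\begin{lemma}\label{lem:minor}
Let $T\in M_D(\C)$, $0<\eta\le1$, $\mathcal K=\eta^2(TT^*+\eta^2)^{-1}$ and
$r=\Tr\mathcal K$. The weights
$\eta^{2|I|}|\det T[I,J]|^2/\det(TT^*+\eta^2)$ define a probability measure
on the pairs with $|I|=|J|$. For real $\lambda_i$,
\begin{equation}\label{eq:chernoff}
 \E\exp\Bigl(\sum_{i\in I}\lambda_i\Bigr)
 \le\exp\Bigl(\sum_i(e^{\lambda_i}-1)\mathcal K_{ii}\Bigr),
\end{equation}
and the same holds for $J$ with $T^*T$ in place of $TT^*$. With
probability at least $0.7$,
\begin{equation}\label{eq:goodminor}
 \begin{gathered}
 |I|\le10r,\qquad \|T[I,J]^{-1}\|\le4D/\eta,\\
 |\det T[I,J]|^2\ge\tfrac1{10}(D+1)^{-20r}\det(TT^*+\eta^2).
 \end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
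Put $\lambda=\operatorname{diag}(\lambda_i)$. The Cauchy--Binet formula
gives
\[
 \sum_{I,J}e^{\sum_{i\in I}\lambda_i}\eta^{2|I|}|\det T[I,J]|^2
 =\det(TT^*+\eta^2e^\lambda).
\]
Thus the left side of \eqref{eq:chernoff} is
$\det(1+\mathcal K^{1/2}(e^\lambda-1)\mathcal K^{1/2})$, which proves
\eqref{eq:chernoff} and $\E|I|=r$. By Cramer's rule, the entries of
$T[I,J]^{-1}$ are ratios of minors with one more row and column deleted.
Hence $\E\|T[I,J]^{-1}\|_{\HS}^2\le\eta^{-2}\E|I|^2\le(D/\eta)^2$. Markov's
inequality gives the first two bounds. For the third, there are at most
$(D+1)^{20r}$ pairs with $|I|\le10r$, so those violating it have total
weight at most $1/10$.
\end{proof}

In the real case we will sometimes need a principal minor.

\begin{lemma}\label{lem:principal}
Let $T\in M_D(\C)$ be symmetric, or antisymmetric with $D$ even. Suppose
that $D$, $\|T\|$ and $\|T[I,J]^{-1}\|$ are at most $R$, where $R\ge2$.
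Then there is $H\subset I\cup J$ with
\[
 |\det T[H,H]|\ge(2R)^{-2|I|}|\det T[I,J]|,\qquad
 \|T[H,H]^{-1}\|\le R^{C_1},
\]
where $C_1\ge1$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $\mathcal B(I,J)$ have columns $e_i$ for $i\in I$ and $Te_j$ for
$j\notin J$. Up to permutations, it is block triangular with diagonal
blocks $T[I,J]$ and an identity. Put $H_0=I\cup J$, and choose
$H\subset H_0$ maximizing $|\det T[H,H]|$. Assume first that this maximum is
positive. Write $T=\left(\begin{smallmatrix}T_1&T_2\\T_3&T_4\end{smallmatrix}\right)$
with $T_1=T[H,H]$. The coordinates, in the basis $\mathcal B(H,H)$, of the
vectors $e_j$ for $j\notin H$ and $Te_i$ for $i\in H$ form the matrix
\[
 \widehat T=\begin{pmatrix}T_1^{-1}&T_1^{-1}T_2\\
 -T_3T_1^{-1}&T_4-T_3T_1^{-1}T_2\end{pmatrix},
 \qquad|\widehat T_{ij}|=|\widehat T_{ji}|.
\]
Its principal minor on a set $E$ is
$\pm\det T[H\triangle E,H\triangle E]/\det T[H,H]$. Maximality, applied to
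sets $E$ of size one and two, gives $|\widehat T_{ij}|\le\sqrt2$ for
$i,j\in H_0$.

The matrices $\mathcal B(I,J)$ and $\mathcal B(H,H)$ share the columns
$Te_j$, $j\notin H_0$. In an orthonormal basis adapted to their span, both
are block triangular with the same first diagonal block. Their second
diagonal blocks, of size $|H_0|\le2|I|$, satisfy $D_{IJ}=D_{HH}G$, where the
entries of $G$ have modulus at most $\sqrt2$. Thus $\|G\|\le2R$, which
gives the determinant bound. The inverse bound follows from
$D_{HH}^{-1}=GD_{IJ}^{-1}$ and block inversion.

Finally, invertible matrices are dense in each of the two symmetry classes.
The determinant bound passes to the limit, so the maximum is always
positive.
\end{proof}

\subsection{Wires}
Let $B$ be irreducible. In the real case, call $B$ \emph{self-dual} if
$B_j^\T=\Omega B_j\Omega^{-1}$ for some $\Omega$ and all $j$. In the
complex case no tuple is called self-dual. Schur's lemma gives
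$\Omega^\T=\pm\Omega$. Replacing $B$ by a similar tuple, which does not
change determinants, we assume that $\Omega$ is the identity or the
standard symplectic matrix. For symmetric inputs, the matrix
$\Omega T=(\Omega\otimes1)T$ is then symmetric or antisymmetric. In the
latter case $m$ is even.

Let $V\subset[N]$, let $X'$ be a tuple of matrices indexed by $V$, symmetric
in the real case, and put $T'=T(X')$. Each index of $T'$ lies over a vertex
of $V$. Given an integer $\ell\ge2$, a \emph{wire} from $a\in V$ to
$b\in V$ is a path $a=c_0,c_1,\ldots,c_p,c_{p+1}=b$ with $p\ge\ell$ distinct
interior vertices outside $V$. We allow $a=b$. Wires with disjoint
interiors \emph{link} two index sets $I,J$ if, for some bijection
$\pi:I\to J$, they consist of one wire from the vertex of $i$ to the
vertex of $\pi(i)$ for each $i\in I$.

A \emph{completion} is a tuple of complex $N\times N$ matrices that equals
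$X'$ on $V\times V$, has entries of modulus at most one on the edges of the
wires and on the loops at their interior vertices, and vanishes elsewhere.
In the real case it must be symmetric. In the complex case its $(a,b)$ and
$(b,a)$ entries are unrelated. These are exactly the symmetries that remain
when the real coordinates of the entries take complex values.

\begin{proposition}[Extraction of a minor]\label{prop:wires}
There are $\ell$ and $C$, depending only on $B$, with the following
property. If the wires have $p_*$ interior vertices in total, then some
completion satisfies $|\det T|\ge C^{-p_*}|\mathsf d|$ in each of these
cases:
\begin{enumerate}[label=(\alph*)]
\item $B$ is not self-dual, the wires link $I$ and $J$, and
$\mathsf d=\det T'[I,J]$;
\item $\Omega^\T=\Omega$, the wires link $H$ to itself, and
$\mathsf d=\det(\Omega T')[H,H]$;
\item $\Omega^\T=-\Omega$, the wires link two complementary halves of $H$,
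and $\mathsf d=\det(\Omega T')[H,H]$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1: a wire produces a word.}
Give each wire edge $e=(c_{i-1},c_i)$ an entry $t_e\in\C^k$. The reversed
edge gets $t_e$ in the real case and $0$ in the complex case. Give each
interior loop an entry $t_c\in\C^k$. Write $B(t)=\sum_jt_jB_j$ and
$g_c=(I+B(t_c))^{-1}$.

Expand $\det T$ at the origin, discarding every term of degree at least two
in some $t_e$. A closed walk along interior edges repeats an edge, so the
interior block has determinant $\prod_c\det(I+B(t_c))$. A walk from $V$ to
$V$ through the interior repeats an edge unless it traverses a whole wire.
Hence the Schur complement is $T'$ plus one term for each wire, namely
\[
 \pm(Z\otimes E_{ab}+Z'\otimes E_{ba}),\qquad
 Z=B(t_{e_1})g_{c_1}B(t_{e_2})\cdots g_{c_p}B(t_{e_{p+1}}).
\]
Here $Z'$ is the reversed product in the real case and zero in the complex
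case. The part of $\det T$ that is linear in every $t_e$ is therefore
$\prod_c\det(I+B(t_c))$ times the mixed derivative of $\det$ at $T'$ in
these directions.

This expression is linear in each matrix $\det(I+B(t_c))g_c$. That matrix
has value $I$ and partial derivatives $(\Tr B_j)I-B_j$ at the origin.
By combining Taylor coefficients, we can thus insert either $I$ or any
$B_j$ at each interior vertex. Choose for each wire a word $w$ with
$p+1\le|w|\le2p+1$, and take $Z=B_w$, with $Z'$ the reversed word in the
real case. By Cauchy's estimates, the resulting mixed derivative has
modulus at most $C^{p_*}\max|\det T|$, the maximum being over completions.

\textit{Step 2: words produce matrix units.}
Put $\widehat B=B\oplus B^\T$ in the real case when $B$ is not self-dual,
and $\widehat B=B$ otherwise. In the first situation
$\widehat B_w=Z\oplus Z'^\T$. By the Burnside--Wedderburn theorem, the
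unital algebra generated by $\widehat B$ is $M_m\oplus M_m$ or $M_m$,
respectively. The nonempty words span an ideal that is nonzero in each
summand. Hence, for some $\ell\ge2$, the nonempty words of length at most
$\ell$ span the whole algebra.

Expand a matrix unit in such words. Repeatedly multiply every word of length
at most $p$ by a fixed expansion of the identity. After at most $p$ rounds
all lengths lie in $[p+1,p+\ell]\subset[p+1,2p+1]$, and the coefficients
have total modulus at most $C^p$. The bound of Step 1 therefore holds when
the direction of the wire for $i$ is $E_{i\pi(i)}$ in case (a). In the
self-dual cases $\Omega Z'=\pm(\Omega Z)^\T$, so it holds for derivatives at
$\Omega T'$ in the directions $E_{i\pi(i)}\pm E_{\pi(i)i}$.

\textit{Step 3: evaluation.}
In case (a), the mixed derivative is $\pm\mathsf d$. In case (b), there are
$|H|$ directions, all supported on $H\times H$. The derivative is
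$\mathsf d$ times the coefficient of $\prod_iu_i$ in the determinant of the
$H\times H$ matrix $\sum_iu_i(E_{i\pi(i)}+E_{\pi(i)i})$. Each cycle of
$\pi$ contributes a factor $\pm2$ to this coefficient.

In case (c), apply Steps 1 and 2 to the Pfaffian of $\Omega T$, which is
also a polynomial and has its own Schur complement formula. The only change
is that $\det(I+B(t_c))$ becomes its square root, so $\Tr B_j$ is halved.
The mixed derivative of the Pfaffian is the Pfaffian of $(\Omega T')[H,H]$,
up to sign. Squaring gives the claim.
\end{proof}

\section{Matrices with bounded Fisher information}\label{sec:fisher}
We first count the small singular values of a polynomial. The tools of
Section~\ref{sec:modify} then give Theorem~\ref{thm:fisher}.

\subsection{Counting small singular values}
Write $\nu_A$ for the empirical distribution of the singular values of $A$.

\begin{proposition}\label{prop:count}
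Let $Q_0$ have degree $D\ge1$, and put $\kappa=8^{-D}/(2D)$. If
$\Phi(X)\le K$, then for every fixed $R$,
\[
 \E\bigl[1_{\{\|X\|\le R\}}\,\nu_{Q_0(X)}([0,t])\bigr]\le Ct^\kappa
 \qquad(t\ge N^{-1/2}).
\]
\end{proposition}
\begin{proof}
\textit{Step 1: integration by parts, uniformly in the polynomial.}
Let $\mathcal Q$ be a large fixed ball in the space of polynomials of degree
at most $D$. For $Q\in\mathcal Q$, let $\cH$ be the Hermitization of $Q(X)$.
For $N^{-1/2}\le\eta\le1/2$, put $G=(i\eta-\cH)^{-1}$ and
\[
 \Lambda_\eta(Q)=N^{-2}\eta^4\sum_E\|G(\partial_E\cH)G\|_{\HS}^2,
\]
where $E$ runs over an orthonormal basis of Hermitian $k$-tuples. We claim
that
\begin{equation}\label{eq:uniform}
 \E\Bigl[1_{\{\|X\|\le R\}}\sup_{Q\in\mathcal Q}\Lambda_\eta(Q)\Bigr]
 \le C\eta.
\end{equation}
We work on $\{\|X\|\le R+1\}$. There $\Lambda_\eta(Q)$ is
$C/\eta$-Lipschitz in $X$ and in $Q$, by the resolvent identity. Let
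$u_Q=\Tr\psi(\cH)$, where $\psi'(a)=\arctan(a/\eta)$. Since $\psi'$ is
bounded, $\|\nabla u_Q\|_{\HS}\le C\sqrt N$. In an eigenbasis of $\cH$,
\[
 \partial_E^2u_Q=\sum_{i,j}
 \frac{\psi'(\lambda_i)-\psi'(\lambda_j)}{\lambda_i-\lambda_j}
 |(\partial_E\cH)_{ij}|^2+\Tr\bigl(\psi'(\cH)\partial_E^2\cH\bigr).
\]
The inequality $|a|\ge|\sin a|$ shows that the divided difference is at
least $\eta^3/((\lambda_i^2+\eta^2)(\lambda_j^2+\eta^2))$. An orthonormal
basis of Hermitian matrices satisfies $\sum_EEAE=(\Tr A)I$, so
$\|\sum_E\partial_E^2\cH\|\le CN$. Hence the Laplacian satisfies
\begin{equation}\label{eq:laplace}
 \Delta u_Q\ge N^2\bigl(\Lambda_\eta(Q)/\eta-C\bigr).
\end{equation}

Choose an $\eta^2$-net $\mathcal Q_0$ of $\mathcal Q$ with at most
$\eta^{-C}$ points. Let $\chi$ be a $1$-Lipschitz cutoff equal to one on
$\{\|X\|\le R\}$ and to zero outside $\{\|X\|\le R+1\}$. Put
\[
 g_Q=\chi\,\frac{\exp(\Lambda_\eta(Q)/\eta^2)}
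 {\sum_{Q'\in\mathcal Q_0}\exp(\Lambda_\eta(Q')/\eta^2)}
 \qquad(Q\in\mathcal Q_0).
\]
Then $\sum_Qg_Q\Lambda_\eta(Q)\ge\chi\sup_{\mathcal Q}\Lambda_\eta-C\eta$
and $\sum_Q\|\nabla g_Q\|_{\HS}\le C\eta^{-3}\le CN^{3/2}$. Integration by
parts gives
\[
 \E\sum_Qg_Q\Delta u_Q
 =-\E\sum_Q\langle\nabla g_Q+g_Q\nabla\log f_N,\nabla u_Q\rangle\le CN^2.
\]
Together with \eqref{eq:laplace}, this proves \eqref{eq:uniform}.

\textit{Step 2: reduction of the degree.}
Suppose that $\|X\|\le R$ and $\theta=\nu_{Q(X)}([0,\eta])>0$. Let $q$ and $p$
be the spectral projections of $Q(X)Q(X)^*$ and $Q(X)^*Q(X)$ on
$[0,\eta^2]$, so that $\tr q=\tr p=\theta$. Let $a\,x_jw$ be a term of $Q$
of top degree. Write the derivative of $Q$ in the $j$th variable as
$E\mapsto\sum_iQ_i'EQ_i''$. An orthonormal basis of Hermitian matrices is
also a complex orthonormal basis of $M_N(\C)$. Therefore
\[
 \Bigl\|\sum_iqQ_i'(X)\otimes Q_i''(X)p\Bigr\|_2^2\le4\Lambda_\eta(Q).
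\]
Apply $\tr\otimes\mathrm{id}$. The polynomial
$\widetilde Q=\sum_i\tr(qQ_i'(X))Q_i''$ satisfies
$\|\widetilde Q(X)p\|_2^2\le4\Lambda_\eta(Q)$. It has degree $\deg Q-1$,
its coefficient of $w$ is $a\theta$, and $\|\widetilde Q\|\le C\|Q\|$. At
least $\theta N/2$ singular values of $\widetilde Q(X)$ are at most
$(8\Lambda_\eta(Q)/\theta)^{1/2}$.

\textit{Step 3: iteration.}
We may assume that $t$ is small. Put $t_i=t^{8^{-i}}$. By
\eqref{eq:uniform}, outside a part of $\{\|X\|\le R\}$ of probability
$Ct^\kappa$, we have $\sup_{\mathcal Q}\Lambda_{t_i}\le t_i^{1/2}$ for all
$i<D$. Suppose in addition that $\nu_{Q_0(X)}([0,t])\ge t^\kappa$. Since
$2^{-i}t^\kappa\ge8t_i^{1/4}$, Step 2 successively gives polynomials
$Q_i\in\mathcal Q$ of degree $D-i$ with
$\nu_{Q_i(X)}([0,t_i])\ge2^{-i}t^\kappa$. The last one is a constant of
modulus at least $ct^{\kappa D}=ct_D^{1/2}$ and at most $t_D$, a
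contradiction.
\end{proof}

\subsection{Convergence of the determinants}

\begin{proof}[Proof of Theorem~\ref{thm:fisher}]
\textit{Step 1: smoothing.}
Let $Y$ be an independent standard Gaussian vector in the space of Hermitian
$k$-tuples, and put $\widetilde X=X+N^{-2}Y$. Translation by $y$ changes the
law of $X$ by at most $\E|\langle y,\nabla\log f_N\rangle|$ in total
variation. The distance between the laws of $X$ and $\widetilde X$ is
therefore at most $N^{-2}(N^3\Phi(X))^{1/2}\to0$. Convolution does not
increase Fisher information, so $\widetilde X$ satisfies (i)--(iii). By
Lemmas~\ref{lem:potentials} and \ref{lem:linear}, it suffices to prove that
$v(\widetilde X)\to v(x)$ in probability for each irreducible pencil
attached to a nonconstant $P$ and to $z\ne P(0)$.

\textit{Step 2: the regularized determinant of a corner.}
Let $A$ consist of the last $\lfloor N/(\log N)^3\rfloor$ vertices, and let
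$X'$ be the restriction of $\widetilde X$ to $V=[N]\setminus A$. Taking a
marginal does not increase the unnormalized Fisher information, so $X'$ also
satisfies (i)--(iii). Put $T'=T(X')$. Almost surely $P(X')-z$ is invertible.
By the inverse formula in Lemma~\ref{lem:linear}, on $\{\|X'\|\le R\}$ we
have $\nu_{T'}([0,t])\le\nu_{P(X')-z}([0,Ct])$ for small $t$. Since
$t^2/(a^2+t^2)\le1_{\{a\le\sqrt t\}}+t$, Proposition~\ref{prop:count} gives
\begin{equation}\label{eq:wegner}
 \E\bigl[1_{\{\|X'\|\le R\}}\Tr\bigl(t^2(T'T'^*+t^2)^{-1}\bigr)\bigr]
 \le CNt^{\kappa/2}\qquad(\eta\le t\le1),\quad\eta=N^{-1/2}.
\end{equation}
Integrating against $\mathrm dt/t$ yields
$\E[1_{\{\|X'\|\le R\}}(v_t(X')-v_\eta(X'))]\le Ct^{\kappa/2}$. For fixed
$t>0$, polynomial approximation shows that $v_t(X')$ and
$v_t(\widetilde X)$ converge to $v_t(x)$ in probability. It follows that
$v(x)$ is finite and that $v_\eta(X')\to v(x)$ in probability. Also
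$v(\widetilde X)\le v_t(\widetilde X)$, which gives the required upper bound.

\textit{Step 3: completion.}
By \eqref{eq:wegner} and Lemma~\ref{lem:minor}, with probability tending to
one there are $I,J$ with $|I|\le N^{1-\kappa/8}$ and
$\log|\det T'[I,J]|\ge Nv(x)-o(N)$. As $\ell|I|\le|A|$, we can link $I$ and
$J$ by wires with $\ell$ interior vertices each.
Proposition~\ref{prop:wires}(a) gives
$\log F_A(\widetilde X)\ge Nv(x)-o(N)$ for $F=\det T$. Conditionally on $X$,
with $\|X\|\le N$, the entries of $\widetilde X$ satisfy the hypotheses of
Theorem~\ref{thm:modify} on the complete graph, with $n=N$. Hence
$Nv(\widetilde X)\ge\log F_A(\widetilde X)-o(N)$ with probability tending
to one.
\end{proof}

\section{Sparse and band matrices}\label{sec:sparse}
Fix an irreducible tuple $B$, and let $\ell$ be as in
Proposition~\ref{prop:wires}. We treat both cases of
Theorem~\ref{thm:sparse} under one hypothesis. There is $n\le N$, tending to
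infinity, such that with $L=\log n$ and $\gamma=L^{-C_0}$:
\begin{enumerate}[label=(H\arabic*)]
\item each row of $S$ has at most $n$ nonzero entries, $S_{ab}\le\gamma$,
and $S_{aa}\ge n^{-K}$;
\item deleting a set $R_0$ of at most $\gamma N$ vertices from the graph of
$S$ leaves components of size at most $n$.
\end{enumerate}
In case (a), and in case (b) when $N_1\le2W^2$, take $n=N$ and
$R_0=\varnothing$. Otherwise take $n=(2W^2)^d$. Divide each coordinate
circle into arcs of length between $W^2$ and $2W^2$, and delete the vertices
having a coordinate among the first $W$ points of an arc.

We use the scales
\[
 \delta=L^{-4},\qquad\eta=\delta^6,\qquad\theta=\eta^6,\qquad\phi=\theta^2.
\]
The letter $\eps$ denotes a positive quantity, changing from line to line,
that is at most $\phi^{-C}\gamma^c$ for large $n$, with exponents $C,c$
depending only on $K$. Only finitely many such exponents occur. We choose
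$C_0>3$ so that every $\eps$ is at most $\phi^5$.

\subsection{Removing narrow cuts}
Put $K'=K+4C_1+10$. An edge is \emph{strong} if $S_{ab}\ge n^{-K'}$, and
\emph{weak} otherwise. All loops are strong. Let $\bar S$ be $S$ with its
weak entries replaced by zero.

\begin{lemma}\label{lem:pieces}
There is a set $R\supset R_0$ with $|R|\le C\phi LN$ such that each component
$U$ of the strong graph on $[N]\setminus R$ has these properties:
\begin{enumerate}[label=(\roman*)]
\item every $Z\subset U$ with $|Z|\le|U|/2$ has at least $\phi|Z|$ strong
neighbors in $U\setminus Z$;
\item $d_a:=\sum_{b\in U}\bar S_{ab}\ge1/4$ for all $a\in U$.
\end{enumerate}
Moreover, $1/(4\gamma)\le|U|\le n$ and $\sum_{a\notin R}(1-d_a)\le C\phi LN$.
\end{lemma}
\begin{proof}
Start with $R=R_0$ and repeat two operations. If $Z$ violates (i), add its
neighbors in $U\setminus Z$ to $R$. If $a\notin R$ and
$\sum_{b\in R}S_{ab}>2/3$, add $a$ to $R$. The first operation at least
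halves the component of each vertex of $Z$, so it adds at most
$\phi N\log_2n$ vertices in total. Each such vertex increases the
$S$-weight of the cut $(R,R^c)$ by at most one. The second operation
decreases that weight by at least $1/3$. This bounds $|R|$. The remaining
claims follow because the weak entries of a row sum to at most $n^{1-K'}$.
\end{proof}

We call these components \emph{pieces}. Until Section~\ref{sec:end} we work
in one piece $U$, and all edges are strong. Put $p(a,b)=\bar S_{ab}/d_a$.
This Markov kernel has entries at most $4\gamma$ and column sums at most $4$.
It acts on functions as $pf$ and on measures as $\mu p$. For
$u:U\to\R$, write
$\|\nabla u\|=\sum_{a,b\in U}\bar S_{ab}|u_a-u_b|$.

\subsection{The reserved network}
A theorem of Olesker-Taylor and Zanetti \cite{OZ} states that a graph on $U$
satisfying (i) carries a symmetric stochastic matrix $q$, supported on its
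edges and on the diagonal, with spectral gap at least
$c\phi^2/(\log|U|)^2$. The matrix
$h=\frac12(\bar S|_U+\operatorname{diag}(1-d_a)+q)$ is therefore symmetric
and stochastic, and
\begin{equation}\label{eq:gap}
 \sum_{e=\{a,b\}}h_e(u_a-u_b)^2\ge\phi^3\sum_{a\in U}(u_a-\bar u)^2,
\end{equation}
where $\bar u$ is the average of $u$.

Put $r_a=d_a$ if $d_a<1-\theta$, and $r_a=1$ otherwise. Make the following
choices independently. \emph{Select} each edge or loop $e$ with probability
$1-e^{-\delta h_e}$. \emph{Mark} each vertex with probability $\delta$.
\emph{Retain} each vertex $a$ with probability $r_a$. Define three disjoint
sets:
\begin{itemize}
\item $\cN$ is the set of endpoints of selected edges;
\item $\cL$ is the set of marked vertices outside $\cN$;
\item $V_U$ is the set of retained, unmarked vertices outside $\cN$.
\end{itemize}
Wires will run through $\cN\cup\cL$, and the matrix entries will be kept on
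$V_U$. The thinning by $r_a$ will restore the row sums lost in
Lemma~\ref{lem:pieces}. Put $\sigma=(1-\delta)e^{-\delta}$.

\begin{lemma}\label{lem:network}
The sets can be chosen so that, for all $a\in U$,
\begin{equation}\label{eq:densities}
 p(a,\cN)=1-e^{-\delta}+O(\eps),\quad
 p(a,\cL)=\delta e^{-\delta}+O(\eps),\quad
 \sum_{b\in V_U}\frac{p(a,b)}{r_b}=\sigma+O(\eps),
\end{equation}
and so that the following holds. Let $\cN=Z\sqcup Z_0\sqcup Z'$, with
$|Z|\le|Z'|$ and no edge between $Z$ and $Z'$. Put
$u_a=p(a,Z)/\delta_*$, where $\delta_*=\max_ap(a,\cN)$. Then
\begin{equation}\label{eq:cuts}
 |Z|\le\phi^{-4}|Z_0|,\qquad\|\nabla u\|\le C\delta^{-3}|Z_0|.
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1: concentration.}
Since $h$ is stochastic, each vertex avoids $\cN$ with probability exactly
$e^{-\delta}$. This gives the means in \eqref{eq:densities}. Each random
choice affects at most two terms of each sum, and
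$\sum_bp(a,b)^2\le4\gamma$. Finner's inequality \cite{Finner} and
Hoeffding's lemma bound all the deviations by $C\sqrt{L\gamma}$ with high
probability. With high probability, also, no vertex meets more than $L$
selected edges.

Let $1_e$ indicate that $e=\{a,b\}$ is selected, and put
$\beta_e(u)=u_a+u_b-2u_au_b$. With high probability, simultaneously for all
$f:U\to\R$,
\begin{equation}\label{eq:sampling}
 \Bigl|\sum_e(1_e-\E1_e)\beta_e(pf)\Bigr|
 \le\eps\sum_a\bigl(|f_a|+f_a^2\bigr).
\end{equation}
For the part linear in $f$, apply Bernstein's inequality to each
coefficient. For the quadratic part, let $p_a$ be the vector $p(a,\cdot)$.
The matrix $Y_e=p_ap_b^\T+p_bp_a^\T$ satisfies $\|Y_e\|\le8\gamma$ and
$Y_e^2\le C\gamma(p_ap_a^\T+p_bp_b^\T)$. Hence
$\|\sum_eh_eY_e^2\|\le C\gamma$, and the matrix Bernstein inequality
\cite{Tropp} applies. Fix an outcome with all these properties.

\textit{Step 2: cuts.}
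We have $0\le u\le1$, so $|u_a-u_b|\le\beta_e(u)\le1$. On $Z'$, $u$ vanishes.
On $Z$, $1-u_a\le C\delta^{-1}p(a,Z_0)+\eps$. Thus
\begin{equation}\label{eq:onZ}
 \sum_{a\in Z}(1-u_a)\le C\delta^{-1}|Z_0|+\eps|Z|.
\end{equation}
A selected edge lies in $Z$, lies in $Z'$, or meets $Z_0$. It follows that
$\sum_e1_e\beta_e(u)\le CL\delta^{-1}|Z_0|+\eps|Z|$. Since
$\E1_e\ge\delta h_e/2$, \eqref{eq:sampling} gives
\begin{equation}\label{eq:variation}
 \sum_eh_e|u_a-u_b|\le C\delta^{-3}|Z_0|+\eps|Z|.
\end{equation}
The first claim in \eqref{eq:cuts} is clear if $|Z_0|\ge\delta^2|Z|$.
Otherwise \eqref{eq:onZ} shows that $u\ge1/2$ on half of $Z$. As
$|Z'|\ge|Z|$, we get $\sum_a(u_a-\bar u)^2\ge c|Z|$, and the claim follows
from \eqref{eq:gap} and \eqref{eq:variation}. The second claim now follows
from \eqref{eq:variation} and $\bar S_{ab}\le2h_{ab}$.
\end{proof}

Summing \eqref{eq:densities} with weights $d_a$ gives
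$|\cN\cup\cL|\le C\delta|U|$.

\subsection{Routing the wires}
For $E\subset U$, let $p^E(a,b)=p(a,b)1_E(b)/p(a,E)$ be the kernel
conditioned to jump into $E$.

\begin{proposition}\label{prop:routing}
Let $I,J$ be sets of indices over $V_U$ with $|I|=|J|$, and let $n_I(a)$,
$n_J(a)$ count their elements over $a$. Put $\alpha=n_Ip^{\cL}$ and
$\beta=n_Jp^{\cL}$. Suppose that, for all $u:U\to\R$,
\begin{equation}\label{eq:balanced}
 \alpha,\beta\le C\eta/\delta,\qquad
 |\langle\alpha-\beta,u\rangle|
 \le C\eta\delta^{-1}\|\nabla u\|+\eps\sum_a|u_a|.
\end{equation}
Then $I$ and $J$ are linked by wires along strong edges, with interiors in
$\cN\cup\cL$.
\end{proposition}
\begin{proof}
\textit{Step 1: entering and leaving the network.}
Split $\cL$ uniformly at random into layers $\cL_0,\ldots,\cL_\ell$. By
Hoeffding's inequality, we can choose the splitting so that, at every vertex,
\[
 p(\cdot,\cL_i)=\frac{p(\cdot,\cL)}{\ell+1}+O(\eps),\quad
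 \bigl((\ell+1)\alpha1_{\cL_1}-\alpha\bigr)p=O(\eps),\quad
 \bigl((\ell+1)\beta1_{\cL_0}-\beta\bigr)p=O(\eps).
\]
Define measures of total mass $|I|$ by
\[
 \alpha_1=n_Ip^{\cL_1},\quad\alpha_{i+1}=\alpha_ip^{\cL_{i+1}},\quad
 \mu=\alpha_\ell p^{\cN},\qquad
 \beta_0=n_Jp^{\cL_0},\quad\nu=\beta_0p^{\cN}.
\]
Then $\alpha_1=(\ell+1)\alpha1_{\cL_1}+O(\eps)$, so
$(\alpha_1-\alpha)p=O(\eps)$. Likewise $(\beta_0-\beta)p=O(\eps)$. Since
$\sum_{a\in\cL}p(a,b)\le C\delta$, all these measures are bounded pointwise
by $C\eta/\delta\le1/4$.

\textit{Step 2: crossing the network.}
Consider a partition of $\cN$ and a function $u$ as in
Lemma~\ref{lem:network}. We have $p^{\cN}(a,Z)=(1+O(\eps))u_a$ and
$\sum_au_a\le C|Z|/\delta$. Because $u=p1_Z/\delta_*$, both
$\langle\alpha_1-\alpha,u\rangle$ and $\langle\beta_0-\beta,u\rangle$ are
$O(\eps|Z|)$. Also
\[
 |\langle\alpha_{i+1}-\alpha_i,u\rangle|
 \le\sum_{a,b}\alpha_i(a)p^{\cL_{i+1}}(a,b)|u_a-u_b|
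 \le C\eta\delta^{-2}\|\nabla u\|.
\]
Combining these estimates with \eqref{eq:balanced} and \eqref{eq:cuts} gives
\[
 |\mu(Z)-\nu(Z)|\le C\eta\delta^{-2}\|\nabla u\|+\eps|Z|\le|Z_0|/4.
\]
By the max-flow min-cut theorem, there is a flow in $\cN$ from $\mu$ to
$\nu$ with unit vertex capacities provided that
\[
 \mu(Z)-\nu(Z)+\mu(Z_0)\le|Z_0|
\]
for every partition with no edge between $Z$ and $Z'$. The left side also
equals $\nu(Z')-\mu(Z')+\nu(Z_0)$. The preceding bound, applied to the
smaller of $Z$ and $Z'$, verifies this condition.

\textit{Step 3: integrality.}
We have constructed a fractional flow of value $|I|$ in the directed network
\[
 I\to\cL_1\to\cdots\to\cL_\ell\to\cN\to\cL_0\to J,
\]
which includes the edges inside $\cN$ and has unit vertex capacities. An
integral flow of the same value exists. It yields $|I|$ disjoint paths, each
with more than $\ell$ interior vertices.
\end{proof}

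\subsection{The density and current of holes}
We first truncate. Put $\rho=\gamma^{1/(12K)}$, and let $\mathcal T$ be the
event that $|\xi_e|\le\min\{n^2,\rho S_e^{-1/2}\}$ for every edge with
$S_e>0$. These thresholds are at least $\gamma^{-1/4}$. By the moment
assumption, the failure probabilities sum to $O(\rho)$ along each row. Hence
\begin{equation}\label{eq:truncation}
 \Pp(\mathcal T)\ge e^{-\eps N}.
\end{equation}
In this subsection we condition on $\mathcal T$. The entries remain
independent and are bounded by $\rho$. The same moment assumption gives
$\sum_b|\E X_j(a,b)|\le\eps$, and $\E\xi_{ab}\xi_{ab}^*=I_k+O(\eps)$ for
$a\ne b$.

Define a tuple $X^U$ on $V_U$ by $X^U_j(a,b)=X_j(a,b)/\sqrt{r_ar_b}$ on
strong edges, and by zero on weak edges. Put $T_U=T(X^U)$. The profile of
$X^U$ is $S'_{ab}=\bar S_{ab}/(r_ar_b)\le16\bar S_{ab}$. Since
$1-\theta\le d_a/r_a\le1$, \eqref{eq:densities} gives
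\begin{equation}\label{eq:rowsums}
 \sum_{b\in V_U}S'_{ab}=\sigma+O(\theta)\qquad(a\in V_U).
\end{equation}
Let $\hat y_a$ and $\hat x_a$ be the traces of the $(a,a)$ blocks of
$\eta^2(T_UT_U^*+\eta^2)^{-1}$ and $\eta^2(T_U^*T_U+\eta^2)^{-1}$. They are
the mean numbers of row holes and column holes over $a$ under the measure of
Lemma~\ref{lem:minor}. Put $y_a=\E\hat y_a$ and $x_a=\E\hat x_a$.

\begin{proposition}\label{prop:local}
We have $x_a,y_a\le C\eta$. There is an antisymmetric real matrix $\Theta$
on $V_U$ such that
\begin{equation}\label{eq:current}
 y_a-x_a=\sum_b\Theta_{ab}+O(\eps),\qquad|\Theta_{ab}|\le\eta\bar S_{ab}.
\end{equation}
With probability at least $1/2$, and with errors uniform over the pieces,
\begin{equation}\label{eq:goodpiece}
 \max_a\bigl(|\hat y_a-y_a|+|\hat x_a-x_a|\bigr)\le\eps,\qquad
 v_\eta(X^U)=v(s)+o(1).
\end{equation}
\end{proposition}
\begin{proof}
For $\eta\le t\le1/\eta$, let $G=(it-\cH)^{-1}$, where $\cH$ is the
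Hermitization of $T_U$. Write $G_{ab}\in M_{2m}(\C)$ for its blocks, and put
$M_a=\E G_{aa}$ and $D_{ab}=\sum_j\mathcal A_jX^U_j(a,b)$.

\textit{Step 1: concentration.}
Fix $a$ and put $g_b=\|G_{ab}\|+\|G_{ba}\|$, so that
$\sum_bg_b^2\le C\eta^{-2}$. Resampling the edge $\{b,c\}$ changes $\cH$ by a
matrix $\Delta_{bc}$ of norm at most $C\rho$. By the second-order resolvent
expansion, it changes $G_{aa}$ by at most
$C\rho g_bg_c+C\eta^{-1}\|\Delta_{bc}\|^2(g_b^2+g_c^2)$. The sum of the
squares of these changes is at most
\[
 C\rho^2\eta^{-6}\Bigl(1+\max_b\sum_c\|\Delta_{bc}\|^2\Bigr).
\]
By Bernstein's inequality, the maximum is bounded in $L^q(\Pp)$ for $q=3L$.
The $L^q$ Efron--Stein inequality \cite[Theorem 2]{BBLM} bounds a centered
function in $L^q$ by $C\sqrt q$ times the $L^q$ norm of the square root of
this sum. Thus $G_{aa}-M_a$ has $L^q$ norm at most $\eps$. Markov's
inequality and a union bound over at most $n$ vertices give the first part of
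\eqref{eq:goodpiece} with probability $1-o(1)$.

\textit{Step 2: the approximate Dyson equation.}
We have $(it-\mathcal J)G_{aa}-\sum_bD_{ab}G_{ba}=I$. The term $b=a$ is
$O(\eps)$. For $b\ne a$, let $G^\circ$ be the resolvent with the edge
$\{a,b\}$ removed. It is independent of $D_{ab}$, and
\[
 G_{ba}=G^\circ_{ba}+G^\circ_{bb}D_{ba}G^\circ_{aa}
 +G^\circ_{ba}D_{ab}G^\circ_{ba}+O(\eta^{-3}\|D_{ab}\|^2).
\]
Multiply by $D_{ab}$, take expectations, and sum over $b$. The first term
contributes $O(\eps)$ by the bound on the means. The remainder does so because
$\E\|D_{ab}\|^3\le C\rho S_{ab}$. In the other two terms, after integrating
out $D_{ab}$, we may replace $G^\circ$ by $G$, since
$\|G-G^\circ\|\le\eps$. The third term is then $O(\eps)$ because
$\sum_bS_{ab}\|G_{ba}\|^2\le C\gamma\eta^{-2}$. The second gives
$\sum_bS'_{ab}\E[\cS(G_{bb})G_{aa}]+O(\eps)$. By Step 1,
\begin{equation}\label{eq:dyson}
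 \Bigl(it-\mathcal J-\sum_bS'_{ab}\cS(M_b)\Bigr)M_a=I+O(\eps).
\end{equation}

\textit{Step 3: stability.}
Consider the Dyson equation on $\bigoplus_aM_{2m}(\C)$ with covariance
$(M_a)_a\mapsto(\sum_bS'_{ab}\cS(M_b))_a$. By \eqref{eq:dyson}, the family
$(M_a)$ solves it with $\Lambda=it-\mathcal J+O(\eps)$. By
\eqref{eq:rowsums}, the constant family $M^\sigma(t)$ solves it with
$\Lambda=it-\mathcal J+O(\theta/\eta)$. Both have negative imaginary part, so
\eqref{eq:stability} gives
\begin{equation}\label{eq:close}
 \|M_a-M^\sigma(t)\|\le C\theta\eta^{-3}=C\eta^3.
\end{equation}
With Lemma~\ref{lem:free}, this proves $x_a,y_a\le C\eta$. Apply the identity
\[
 \tfrac12\log(\lambda^2+\eta^2)=\log(1/\eta)+\tfrac12\log(1+\eta^2\lambda^2)
 -\int_\eta^{1/\eta}\frac{t\dd t}{\lambda^2+t^2}
\]
to the singular values of $T_U$ and of $T(\sqrt\sigma\,s)$. Since
$\E\|T_U\|_2^2\le C$, Step 1 and \eqref{eq:close} give
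$\E|v_\eta(X^U)-v_\eta(\sqrt\sigma\,s)|\le C\eta^2$. Lemma~\ref{lem:free}
now gives the second part of \eqref{eq:goodpiece} with probability $1-o(1)$.

\textit{Step 4: the current.}
Take $t=\eta$ and put $\Gamma=\operatorname{diag}(I_m,-I_m)$. This matrix
anticommutes with $\mathcal J$ and with every $\mathcal A_j$, and
$M_a^*=-\Gamma M_a\Gamma$. Taking complex conjugates of traces shows that
$\Re\Tr(\Gamma\mathcal JM_a)=0$ and that
\[
 \omega_{ab}=\Re\Tr\bigl(\Gamma\cS(M_b)M_a\bigr)
 \quad\text{satisfies}\quad\omega_{ab}=-\omega_{ba}.
\]
In particular $\omega_{aa}=0$, so
$|\omega_{ab}|\le C\eta^{-1}\|M_a-M_b\|\le C\eta^2$. Finally,
$i\eta\Tr(\Gamma M_a)=y_a-x_a$ and $\Tr\Gamma=0$. Multiplying
\eqref{eq:dyson} by $\Gamma$ and taking the real part of the trace proves
\eqref{eq:current} with $\Theta_{ab}=S'_{ab}\omega_{ab}$.
\end{proof}

\subsection{Completion of the proofs}\label{sec:end}

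\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $\mathcal G$ be the event that $\mathcal T$ holds and that
\eqref{eq:goodpiece} holds in every piece. There are at most $4\gamma N$
pieces, and they are independent given $\mathcal T$. By
\eqref{eq:truncation},
\begin{equation}\label{eq:goodevent}
 \Pp(\mathcal G)\ge e^{-\eps N}2^{-4\gamma N}\ge e^{-N/L^3}.
\end{equation}
In the first three steps we fix an outcome in $\mathcal G$.

\textit{Step 1: holes and wires in one piece.}
Sample $(I,J)$ from the measure of Lemma~\ref{lem:minor} for $T_U$. Here
$r\le C\eta|U|$. The kernel $p^{\cL}$ has entries at most $C\gamma/\delta$
and column sums at most $C/\delta$. The Chernoff bound from
\eqref{eq:chernoff}, together with \eqref{eq:goodpiece}, shows that with
probability $1-o(1)$,
\[
 n_Ip^{\cL}=yp^{\cL}+O(\eps),\qquad n_Jp^{\cL}=xp^{\cL}+O(\eps)
\]
at every vertex. Fix such a pair that also satisfies \eqref{eq:goodminor}.
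We have $yp^{\cL}\le C\eta/\delta$ and
$|\langle yp^{\cL}-y,u\rangle|\le C\eta\delta^{-1}\|\nabla u\|$, and the same
bounds for $x$. By \eqref{eq:current} and antisymmetry,
\[
 |\langle y-x,u\rangle|\le\eta\|\nabla u\|+\eps\sum_a|u_a|.
\]
Thus \eqref{eq:balanced} holds, and Proposition~\ref{prop:routing} links $I$
and $J$.

If $B$ is self-dual, we use a principal minor instead. Multiplication by
$\Omega$ only permutes the rows over each vertex and changes signs.
Lemma~\ref{lem:principal}, applied to $\Omega T_U$ with $R=n^2$, gives a set
$H$ with $n_H\le n_I+n_J$. Hence $n_Hp^{\cL}\le C\eta/\delta$. If $\Omega$ is
symmetric, the pair $(H,H)$ satisfies \eqref{eq:balanced} trivially. If
$\Omega$ is antisymmetric, then $|H|$ is even, because $(\Omega T_U)[H,H]$ is
invertible. Pair the elements of $H$ arbitrarily, and split each pair at
random between two halves $H_1,H_2$. Hoeffding's inequality gives a splitting
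with $(n_{H_1}-n_{H_2})p^{\cL}=O(\eps)$, which satisfies
\eqref{eq:balanced}.

In every case we obtain the wires required in Proposition~\ref{prop:wires}
for a submatrix whose inverse has norm at most $n^{2C_1}$. The logarithm of
the modulus of its determinant is at least
$|V_U|v_\eta(X^U)-C\eta L|U|$.

\textit{Step 2: a good modification.}
Put $V=\bigcup_UV_U$ and $A=[N]\setminus\{a\in V:r_a=1\}$. By
Lemma~\ref{lem:pieces}, at most $C\phi LN/\theta$ vertices have $r_a<1$.
Every other vertex of $A$ lies in $R$ or in one of the sets $\cN\cup\cL$.
Therefore $|A|\le C\delta N\le N/L^3$.

Let $X'$ be the tuple on $V$ that equals $\bigoplus_UX^U$ on strong edges and
$X$ on weak edges. On $\mathcal T$, the weak edges contribute a matrix of norm
at most $Cn^{3-K'/2}\le n^{-2C_1-1}$ to $T(X')$. By the inverse bound in
Step 1, they change the logarithm of the product of the chosen minors by
$O(N/n)$. Proposition~\ref{prop:wires} gives a completion with
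$\log|\det T|\ge Nv(s)-o(N)$. It differs from $X$ only on edges meeting $A$.
The wire edges and loops are strong, so its coordinates in the normalization
\eqref{eq:model} have modulus at most $n^{K'}$. Use Theorem~\ref{thm:modify}
with its constant $K$ enlarged accordingly. For $F=\det T$ we have shown that
\begin{equation}\label{eq:lower}
 \log F_A(\xi)\ge Nv(s)-o(N)\qquad\text{on }\mathcal G.
\end{equation}

\textit{Step 3: the upper bound.}
The matrix $T(X)$ differs from $(\bigoplus_UT_U)\oplus I$ by the contribution
of the weak edges and by a matrix of rank at most $2m|A|$. All these matrices
have norm at most $Cn$. By interlacing, their regularized logarithmic
determinants differ by $O(|A|\log(n/\eta))+o(N)=o(N)$. Thus
\eqref{eq:goodpiece} gives
\begin{equation}\label{eq:upper}
 \log|F(\xi)|\le Nv_\eta(X)\le Nv(s)+o(N)\qquad\text{on }\mathcal G.
\end{equation}

\textit{Step 4: conclusion.}
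Fix $0<t<1$. By \eqref{eq:goodevent}, for large $N$ the event $\mathcal G$ has
larger probability than the exceptional event of Theorem~\ref{thm:modify}.
Some outcome therefore satisfies \eqref{eq:lower}, \eqref{eq:upper} and both
conclusions of that theorem. It follows that
$|\E\log|F|-Nv(s)|\le tN+o(N)$, and hence that $\E v(X)\to v(s)$. The first
estimate of Theorem~\ref{thm:modify} and Lemma~\ref{lem:linear} now give
\eqref{eq:deviation}. The Borel--Cantelli lemma and
Lemma~\ref{lem:potentials} give almost-sure weak convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hausdorff}]
The $X_j$ are independent centered Gaussian matrices with $\E X_j^2=I$. The
covariance matrix of the entries of each has norm $o((\log N)^{-3})$. By
\cite[Theorems 1.3 and 2.10]{BBvH}, almost surely $\|Q(X)\|\to\|Q(s)\|$ for
every polynomial $Q$. Taking $Q=R-(P-z)^*(P-z)$ with $R$ large shows that the
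least singular value of $P(X)-z$ converges to that of $P(s)-z$. These functions
are $1$-Lipschitz in $z$, so the convergence is locally uniform. Since
$\|P(X)\|$ is bounded, $\spec P(X)$ eventually lies in any given neighborhood
of $\spec P(s)$. Conversely, the support of $\mu_{P(s)}$ is $\spec P(s)$
\cite[Theorem 1.3]{CKMYZ}. By Theorem~\ref{thm:sparse}, every open disk
meeting $\spec P(s)$ eventually contains an eigenvalue. A finite cover of
$\spec P(s)$ completes the proof.
\end{proof}

\end{document}
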